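\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbf X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}

\title{Sparse Polynomials Have Few High-Dimensional Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

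\begin{document}
\maketitle

\begin{abstract}
We study the factors of an $n$-variate $s$-sparse polynomial $f$ of arbitrary individual degree $D$ in characteristic zero. The \emph{dimension} of a polynomial is that of its Newton polytope.
\begin{enumerate}
\item We show that $f$ has at most $(1+o(1))\log s/\log k$ irreducible factors of dimension at least $k$, whenever $k=(\log s)^{\omega(1)}$. The bound is independent of $n$ and $D$, and it is asymptotically optimal. Moreover, after at most $\log s$ irreducible factors are removed, the rest of $f$ has dimension $O(\log^6 s)$.

\item We deduce that every divisor of $f$ that is a product of $t$-sparse polynomials has at most $t^{\log s}(D+1)^{O(\log^6 s)}$ terms. Von zur Gathen and Kaltofen asked in 1985 whether factors of sparse polynomials have quasipolynomial size. Our results give a positive answer for all products of sparse polynomials, and for all but $\log s$ of the irreducible factors. The remaining irreducible factors are not bounded here.

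\item Over $\Q$, we show that $f$ has only $s^{O(d)}$ monomial-free divisors of individual degree at most $d$. We compute a list containing the $t$-sparse ones in deterministic time $\poly(n,(stD)^d)$. For constant $d$, this improves the list size and running time of Bhattacharjee, Kothary, Rai and Saraf from quasipolynomial to polynomial. As in their work, the list may have spurious entries.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

A polynomial is \emph{$s$-sparse} if it has at most $s$ monomials. Sparse polynomials are easy to test and to interpolate deterministically~\cite{KS01}, but their factors are poorly understood. The difficulty is cancellation. For example,
\begin{equation}\label{eq:cyclo}
\prod_{i=1}^{r}(X_i^D-1)=\prod_{i=1}^{r}(X_i-1)\cdot\prod_{i=1}^{r}(1+X_i+\dots+X_i^{D-1})
\end{equation}
has $s=2^r$ terms and a divisor with $D^{\log s}$ terms. In characteristic $p$ the gap can be exponential, since
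\begin{equation}\label{eq:frob}
(X_1+\dots+X_n)^{p-1}\quad\text{divides}\quad X_1^p+\dots+X_n^p.
\end{equation}
In both examples the large divisor is itself a product of sparse polynomials.

Von zur Gathen and Kaltofen~\cite{GK85} gave a randomized algorithm for sparse factorization and raised two problems. The first is whether the factors can have more than quasipolynomially many terms. The second is how to check a proposed factorization $f=g_1\cdots g_m$ deterministically, given that the partial products might be huge. See~\cite{CS26} for a recent account of both.

Most progress concerns inputs of bounded individual degree $d$. Volkovich~\cite{Vol17} showed that for $d=2$ all factors are $s$-sparse. Bhargava, Saraf and Volkovich~\cite{BSV20} proved the bound $s^{O(d^2\log n)}$ for every $d$. Chuyoon and Shpilka~\cite{CS26} showed that there are at most $d\log s$ non-monomial irreducible factors, and used this to find all sparse divisors in polynomial time. Bhattacharjee, Kothary, Rai and Saraf~\cite{BKRS26} compute in polynomial time a list of circuits that includes every monomial-free factor.

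The last work also treats inputs of unbounded individual degree $D$. It shows that there are at most $\binom{D}{\le d}^{\log s}$ monomial-free divisors of individual degree at most $d$, where $\binom D{\le d}=\sum_{i\le d}\binom Di$, and it lists candidates for them in quasipolynomial time. It leaves open how to discard the false candidates, which is a divisibility problem.

Less is known when the degrees of the factors are also unrestricted. Factoring and checking a factorization can be done in deterministic subexponential time~\cite{BKRSS25,LST21}. Faster checks are known for special factors, such as sums of univariates~\cite{SSS13} and polynomials of bounded individual degree~\cite{BV25}. The Diophantine literature contains structure theorems that are uniform in the degree~\cite{FMZ18,AS19}, but they treat $s$ as a constant. Over $\Q$, the number of non-cyclotomic factors is polynomial in the bit length of the input~\cite{AKS07}. None of these results rules out an example like \eqref{eq:frob} in characteristic zero.

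\subsection{Our Results}

We classify factors by dimension rather than by degree. The \emph{dimension} $\dim g$ of a nonzero polynomial $g$ is the dimension of the affine span of its exponent vectors. Thus $\dim g\le k$ means that $g$ is a monomial times a Laurent polynomial in $k$ Laurent monomials. The distinction between dimension one and higher dimension is already important in algorithms for lacunary polynomials~\cite{Gre16}.

Informally, we prove the following.
\begin{enumerate}
\item Every factor of large dimension $k$ multiplies the least possible number of terms by nearly $k$, whatever the degrees and coefficients.
\item In characteristic zero, a product of sparse polynomials that divides a sparse polynomial has quasipolynomial size.
\item Over $\Q$, the quasipolynomial divisor bound of~\cite{BKRS26} can be replaced by a polynomial one, constructively.
\end{enumerate}
Throughout, logarithms are to base $2$ and
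\[
\ell=\lfloor\log s\rfloor+1 .
\]

\paragraph{Counting high-dimensional factors.}

\begin{theorem}[Main Theorem 1]\label{thm:main1}
Let $\F$ have characteristic $0$, let $f\in\F[X_1,\dots,X_n]$ be nonzero and $s$-sparse, and let $b\ge2$ be an integer. If $g_1\cdots g_m$ divides $f$ and $\dim g_i\ge 3b\ell^5$ for every $i$, then $b^m\le s$.
\end{theorem}

The $g_i$ need not be sparse, irreducible or distinct. For $k=(\log s)^{\omega(1)}$, taking $b=\lfloor k/(3\ell^5)\rfloor$ shows that at most $(1+o(1))\log s/\log k$ irreducible factors, counted with multiplicity, have dimension at least $k$.

\begin{remark}
This count is optimal. A product of $m$ affine forms in disjoint sets of $k$ variables has at most $(k+1)^m$ terms. Some lower threshold on the dimension is also needed. Over $\C$, the polynomial \eqref{eq:cyclo} is the product of the $D$ polynomials $\prod_i(X_i-\zeta)$ with $\zeta^D=1$, and each has dimension $\log s$.
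\end{remark}

\paragraph{Sparsity of divisors.}

\begin{theorem}[Main Theorem 2]\label{thm:main2}
Let $\F$ have characteristic $0$, and let $f\in\F[X_1,\dots,X_n]$ be nonzero and $s$-sparse with individual degree at most $D$.
\begin{enumerate}
\item We can write $f=f_0\,g_1\cdots g_m$, where $m\le\log s$, the $g_i$ are irreducible, and $\dim f_0\le6\ell^6$. Every divisor of $f_0$ has at most $(D+1)^{6\ell^6}$ terms.
\item Every divisor of $f$ that is a product of any number of $t$-sparse polynomials has at most $t^{\log s}(D+1)^{6\ell^6}$ terms.
\end{enumerate}
\end{theorem}

By \eqref{eq:cyclo}, the bound in the second part cannot be made polynomial. By \eqref{eq:frob}, the hypothesis on the characteristic cannot be dropped.

It follows that schoolbook multiplication and division already run in quasipolynomial time on the following problems.

\begin{corollary}\label{cor:alg}
Let $f\in\Q[X_1,\dots,X_n]$ be as above, let $t$ be given, and put $Q=t^{\log s}(D+1)^{6\ell^6}$. The following can be done deterministically in time polynomial in $Q$ and the input size.
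\begin{enumerate}
\item Given $t$-sparse polynomials $g_1,\dots,g_m$, decide whether $f=g_1\cdots g_m$.
\item Given a nonzero polynomial $g$, decide whether $g$ divides $f$, under the promise that all irreducible factors of $f$ are $t$-sparse.
\end{enumerate}
\end{corollary}

The promise in the second part is the one in~\cite[Question 1]{DST24}. Under it, the false candidates can be removed from the list that~\cite{BKRS26} produces for general sparse polynomials.

\begin{remark}[What is not proved]
We do not bound the sparsity of the exceptional factors $g_1,\dots,g_m$ in Theorem~\ref{thm:main2}. So we fall short of a full answer to the first question of~\cite{GK85}, and we cannot remove the promise in Corollary~\ref{cor:alg}.
\end{remark}

\paragraph{Divisors of bounded individual degree.}
Call a polynomial \emph{monomial-free} if no variable divides it. The bound $\binom D{\le d}^{\log s}$ of~\cite{BKRS26} is attained over $\C$, by an example built from roots of unity. Over $\Q$ the dependence on $D$ disappears.

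\begin{theorem}[Main Theorem 3]\label{thm:main3}
There is an absolute constant $C$ such that the following holds. Let $f\in\Q[X_1,\dots,X_n]$ be nonzero and $s$-sparse with individual degree at most $D$, and let $1\le d\le D$. Up to scalars, $f$ has at most $s^{Cd}$ monomial-free divisors of individual degree at most $d$.

Moreover, given $t$, a deterministic algorithm running in time $\poly(n,(stD)^d)$ outputs at most $s^{Cd}$ polynomials that include, up to scalars, every such divisor with at most $t$ terms.
\end{theorem}

Multilinear divisors of $f$ are $s$-sparse~\cite{Vol15}. Hence a list containing all monomial-free multilinear divisors of a general sparse polynomial over $\Q$ can be found in polynomial time.

\subsection{Proof Overview}

\subsubsection{High-Dimensional Factors}

Haj\'os~\cite{Haj53} observed that a univariate polynomial with a nonzero root of multiplicity $m$ has more than $m$ terms. A single point of multiplicity $m$ gives no more than this in many variables. Exponential lower bounds are known for multiples of particular products, such as $\prod_i(1+X_i)$~\cite{For15,FSTW21}. To handle arbitrary factors, we use a whole subvariety of points of multiplicity $m$.

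\paragraph{Step 1: Making the factors meet.}
We want $g_1,\dots,g_m$ to vanish on a common subvariety $W$ of $(\C^\times)^n$ of codimension at most $m$. They may have no common zero, as happens for $u-1$ and $u-2$. They do meet in a toric compactification, so suitable initial forms of the $g_i$ have such a $W$. An intersection number lets us choose these initial forms with little loss of dimension.

\paragraph{Step 2: If $W$ is curved, then $f$ has many terms.}
Write $xy$ for the coordinatewise product of two points. The matrix $(f(xy))_{x,y}$ has rank at most $s$. Translate $W$ so that it contains the identity, and let $x,y$ range over nearby points of $W$. To leading order, the displacement of $xy$ from $W$ is a bilinear map $B$, the second fundamental form of $W$ in logarithmic coordinates. So $f(xy)$ starts with a form of degree $m$ in $B$. If $B$ has high rank, this form restricts to $(a_1b_1+\dots+a_\kappa b_\kappa)^m$ for a large $\kappa$. Its coefficient matrix, in the sense of Nisan~\cite{Nis91}, has rank $\binom{\kappa+m-1}{m}$.

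\paragraph{Step 3: If $W$ is flat, then we fix a few monomials.}
If $B$ has low rank in some normal direction, a residue argument in the style of Ax~\cite{Ax71} shows that a few monomials are algebraically dependent on $W$. Fixing their values lowers the codimension of $W$. After at most $m$ repetitions, either Step~2 applies or $f$ has become identically zero.

\paragraph{Step 4: Halving the sparsity.}
If fixing a few monomials kills $f$, then the terms of $f$ merge in groups of size at least two. Fixing the same monomials to generic values therefore halves the sparsity, and it costs the $g_i$ only a few dimensions. We then return to Step~1. This can happen at most $\log s$ times. The use of halving to bound the recursion depth follows~\cite{BKRS26}.

\subsubsection{Divisors of Bounded Individual Degree}

We generate candidates as in~\cite{BSV20,CS26,BKRS26}, by recursing on leading coefficients. To keep the list short, we add a test along a second recursion, which follows the \emph{sparsest} coefficient. If a variable occurs with $\kappa$ distinct exponents, this divides the sparsity by at least $\kappa$. A theorem of Lenstra~\cite{Len99} allows only $\kappa^{O(d)}$ choices for the corresponding part of a divisor. The product of these bounds is $s^{O(d)}$, and it also applies to false candidates that pass the test.

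\subsection{Organization}

Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:mult} carries out Steps~2 and~3. Section~\ref{sec:products} carries out Steps~1 and~4 and proves Theorem~\ref{thm:main1}. Theorem~\ref{thm:main2} and Corollary~\ref{cor:alg} follow in Section~\ref{sec:divisors}. Section~\ref{sec:rational} proves Theorem~\ref{thm:main3} and is independent of Sections~\ref{sec:mult}--\ref{sec:divisors}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Convention on fields.}
A finitely generated field of characteristic $0$ embeds in $\C$, and an embedding preserves supports and divisibility. It therefore suffices to prove Theorem~\ref{thm:main1} over $\C$. We prove it for Laurent polynomials, viewed as functions on the torus $\T=(\C^\times)^n$.

\paragraph{Convention on running times.}
Running times over $\Q$ omit a polynomial factor in the bit length of the input coefficients.

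\subsection{Notation}

Let $f=\sum_\alpha f_\alpha\X^\alpha$ be a Laurent polynomial. We write $\|f\|$ for its number of terms. If $f\ne0$, then $\Newt(f)$ is the convex hull of its exponents, and $L(f)\subseteq\R^n$ is the span of their differences. Thus $\dim f=\dim L(f)$. By Ostrowski's theorem $\Newt(gh)=\Newt(g)+\Newt(h)$, so
\[
L(gh)=L(g)+L(h).
\]
For $w\in\R^n$, the \emph{initial form} $\init_w f$ is the sum of the terms of $f$ that minimize $\langle w,\alpha\rangle$. It satisfies $\init_w(gh)=\init_w g\cdot\init_w h$.

The \emph{multiplicity} of $f$ at a point of $\T$ is its order of vanishing there.

\subsection{Cosets}

A matrix in $\mathrm{GL}_n(\Z)$ defines a monomial change of variables. Such a change preserves sparsity, dimension and multiplicities. A \emph{coset of codimension $r$} is a subset of $\T$ that, after such a change, has the form
\[
\{X_1=a_1,\dots,X_r=a_r\},\qquad a\in(\C^\times)^r .
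\]
We identify it with a torus of dimension $n-r$. Restricting $f$ to a coset cannot increase $\|f\|$ or decrease a multiplicity. A coset of a coset is a coset, and the codimensions add.

\begin{lemma}\label{lem:halve}
Suppose that $f\neq0$ vanishes on a coset of codimension $r$. Then there is a coset $K$ of codimension $r$ such that $f|_K\ne0$, $\|f|_K\|\le\|f\|/2$, and $\dim(g|_K)\ge\dim g-r$ for every divisor $g$ of $f$.
\end{lemma}

\begin{proof}
Change variables as above, and view $f$ as a Laurent polynomial in $X_{r+1},\dots,X_n$. Each nonzero coefficient vanishes at $a$, so it has at least two terms. Hence there are at most $\|f\|/2$ such coefficients.

Up to units, $f$ has finitely many divisors. Choose $a'\in(\C^\times)^r$ at which no nonzero coefficient of any divisor vanishes, and let $K$ be the corresponding coset. The support of $g|_K$ is the projection of the support of $g$ to the last $n-r$ coordinates. This projection loses at most $r$ dimensions.
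\end{proof}

The next lemma is a classical special case of the results of~\cite{Ax71}.

\begin{lemma}\label{lem:ax}
Let $V\subseteq\T$ be an irreducible subvariety, and let
$\Lambda=\{\alpha\in\Z^n:\X^\alpha\text{ is constant on }V\}$.
Then $\Z^n/\Lambda$ is torsion-free and $\rank\Lambda\le\operatorname{codim}V$. If $\gamma\in\C^n$ and the form $\sum_i\gamma_i\,dX_i/X_i$ vanishes on a dense open subset of $V$, then $\gamma$ lies in the complex span of $\Lambda$.
\end{lemma}

\begin{proof}
A function on $V$ with a constant power is constant, which gives the first claim. The second holds because $V$ lies in a coset of codimension $\rank\Lambda$.

For the last, write $\gamma=\sum_j\beta_j\alpha_j$, where $\alpha_j\in\Z^n$ and the $\beta_j\in\C$ are linearly independent over $\Q$. Take a normal projective model of $V$. The residue of the form along a prime divisor $E$ is $\sum_j\beta_j\operatorname{ord}_E(\X^{\alpha_j})$, and it is zero. So every $\X^{\alpha_j}$ has no zeros or poles and is therefore constant.
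\end{proof}

\subsection{Toric Compactifications}\label{sec:toric}

Let $g_1,\dots,g_m$ be nonzero Laurent polynomials. There is a smooth projective toric variety $Y\supseteq\T$ whose fan refines the normal fans of all the $\Newt(g_i)$. Each $\Newt(g_i)$ defines a globally generated line bundle $A_i$ on $Y$, whose sections are the Laurent polynomials supported in $\Newt(g_i)$. Let $\phi_i$ be the associated morphism to projective space. We use two standard facts, which also underlie Bernstein's theorem~\cite{Ber75}. See~\cite[Sections 3.1, 3.4 and 5.4]{Ful93} and~\cite[Theorem 5.1.8]{Sch14}.

\begin{description}
\item[(T1)] The intersection number of $n$ globally generated line bundles on $Y$ is $n!$ times the mixed volume of their polytopes. It is positive if and only if, for every $j$, any $j$ of these polytopes have a Minkowski sum of dimension at least $j$. The polytope of an ample bundle has dimension $n$.

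\item[(T2)] The variety $Y$ is a finite union of $\T$-orbits. For each orbit $O$ there is a vector $w$ with the following property. Under the quotient map $\T\to O$, the section $g_i|_O$ pulls back to $\init_w g_i$ up to a unit, and $\phi_i|_O$ pulls back to the map given by the monomials in $\Newt(\init_w g_i)$. In particular, for $I\subseteq\{1,\dots,m\}$, the image of $O$ under $(\phi_i)_{i\in I}$ has dimension $\dim\prod_{i\in I}\init_w g_i$.
\end{description}

\subsection{Sparse Polynomials over the Rationals}

We use the construction of Klivans and Spielman in the form given in~\cite{CS26,BKRS26}.

\begin{theorem}[\cite{KS01}]\label{thm:ks}
Consider the nonzero $t$-sparse polynomials in $\Q[X_1,\dots,X_n]$ of individual degree at most $\Delta$.
\begin{enumerate}
\item In time $\poly(n,t,\Delta,l)$ one can construct a subset of $\Q^n$ that contains a common nonzero of any $l$ of them.
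\item In time $\poly(n,t,\Delta)$ one can construct $\cG\in\Q[Z_1,\dots,Z_4]^n$, of degree $\poly(n,t,\Delta)$, such that each of them, say $P$, satisfies $P(\cG)\ne0$ and can be recovered from $P(\cG)$ in time $\poly(n,t,\Delta)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Len99}]\label{thm:lenstra}
A nonzero polynomial in $\Q[X]$ with at most $\kappa$ terms has $O(\kappa^22^jj\log(2j\kappa))$ monic irreducible factors of degree at most $j$ other than $X$.
\end{theorem}

\begin{corollary}\label{cor:lenstra}
For an absolute constant $C$, such a polynomial has at most $\kappa^{Cd}$ monic divisors of degree at most $d$ that are prime to $X$.
\end{corollary}

\begin{proof}
This is clear for $\kappa=1$. For $\kappa\ge2$, the bound in Theorem~\ref{thm:lenstra} is at most $\kappa^{(C-1)j}$ for a suitable $C$. There are $2^d$ sequences of positive integers with sum at most $d$. Each is the sequence of degrees of at most $\kappa^{(C-1)d}$ sequences of irreducible factors.
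\end{proof}

\section{Sparse Polynomials Vanishing to High Order}\label{sec:mult}

The goal of this section is the following theorem. It says that a sparse polynomial can vanish to high order in small codimension only if fixing a few monomials kills it.

\begin{theorem}\label{thm:mult}
Let $\kappa,\mu\ge1$, and let $f$ be a Laurent polynomial with $\|f\|<\binom{\kappa+\mu-1}{\mu}$. Suppose that $f$ has multiplicity at least $\mu$ at every point of an irreducible subvariety $W\subseteq\T$ of codimension $c$. Then $f$ vanishes on a coset of codimension at most
\[
\lambda(c)=\sum_{j=1}^{c}\bigl(j(\kappa+2)-1\bigr).
\]
\end{theorem}

Suppose that $c\ge1$, and let $z$ be a smooth point of $W$. We use the logarithmic chart
\[
\xi\longmapsto ze^{\xi}=(z_1e^{\xi_1},\dots,z_ne^{\xi_n}).
\]
Let $U\subseteq\C^n$ be the tangent space of $W$ at $z$ in this chart, and let $U'$ be a complement, so $\dim U'=c$. Near $z$,
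\[
W=\{ze^{u+q(u)}:u\in U\text{ small}\},
\]
where $q$ is a holomorphic $U'$-valued function with no constant or linear term. Let $B:U\times U\to U'$ be the second derivative of $q$ at $0$.

\begin{definition}
$W$ is \emph{$\kappa$-curved at $z$} if, for every nonzero linear functional $\eta$ on $U'$, the bilinear form $\eta\circ B$ has rank at least $c\kappa$.
\end{definition}

This condition has an algebraic description that does not involve $U'$. Let $N$ be the conormal bundle of the smooth locus of $W$. It consists of the pairs $(z,\gamma)$, with $\gamma\in\C^n$, such that $\sum_i\gamma_i\,dX_i/X_i$ vanishes on the tangent space of $W$ at $z$. Define $\Gamma:N\to\C^n$ by $\Gamma(z,\gamma)=\gamma$. In the chart above, $N$ has coordinates $(u,\eta)$, and
\[
\Gamma(u,\eta)=(-\eta\circ dq_u,\ \eta)\in U^*\oplus U'^*.
\]
Differentiating at $u=0$ gives
\begin{equation}\label{eq:gauss}
\rank d\Gamma_{(0,\eta)}=c+\rank(\eta\circ B).
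\end{equation}

\paragraph{The curved case.}

\begin{lemma}\label{lem:curved}
Suppose that $W$ is $\kappa$-curved at $z$, and that $f$ has multiplicity exactly $\mu$ at all points of $W$ near $z$. Then $\|f\|\ge\binom{\kappa+\mu-1}{\mu}$.
\end{lemma}

\begin{proof}
Use local coordinates $(u,y)\in U\times U'$ in which $W$ is given by $y=0$. Since $f$ has multiplicity $\mu$ along $W$,
\[
f\bigl(ze^{u+q(u)+y}\bigr)=\sum_{|\nu|\ge\mu}\varphi_\nu(u)\,y^\nu .
\]
The form $\Phi(y)=\sum_{|\nu|=\mu}\varphi_\nu(0)y^\nu$ is nonzero, because the multiplicity at $z$ is exactly $\mu$.

For small $u,v\in U$, define
\[
E(u,v)=f\bigl(ze^{u+q(u)}e^{v+q(v)}\bigr)
=\sum_\alpha f_\alpha z^\alpha\,e^{\langle\alpha,u+q(u)\rangle}\,e^{\langle\alpha,v+q(v)\rangle}.
\]
The point at which $f$ is evaluated has local coordinates $(u+v,y)$, where
\[
y=q(u)+q(v)-q(u+v)=-B(u,v)+(\text{terms of degree at least }3).
\]
Therefore $E(u,v)$ equals $(-1)^\mu\Phi(B(u,v))$ plus terms of total degree greater than $2\mu$. Taking the part of bidegree $(\mu,\mu)$ gives polynomials $P_\alpha,Q_\alpha$ such that
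\begin{equation}\label{eq:lowrank}
\Phi(B(u,v))=\sum_{\alpha:\,f_\alpha\ne0}P_\alpha(u)\,Q_\alpha(v).
\end{equation}

Next we find $u_1,\dots,u_\kappa\in U$ for which the map
\[
U\to(U')^\kappa,\qquad v\longmapsto\bigl(B(u_1,v),\dots,B(u_\kappa,v)\bigr)
\]
is surjective. It fails to be surjective exactly when $\sum_i\eta_i(B(u_i,\cdot))=0$ for some nonzero tuple of functionals $(\eta_1,\dots,\eta_\kappa)$. For a fixed tuple, the solutions $(u_1,\dots,u_\kappa)$ form a subspace of $U^\kappa$ of codimension at least $\max_i\rank(\eta_i\circ B)\ge c\kappa$. Up to scaling, the tuples form a variety of dimension $c\kappa-1$. So these subspaces do not cover $U^\kappa$, and the required $u_i$ exist.

Pick $y_0\in U'$ with $\Phi(y_0)\ne0$. By surjectivity there are $v_1,\dots,v_\kappa\in U$ with $B(u_i,v_j)=\delta_{ij}y_0$. Substitute $u=\sum_ia_iu_i$ and $v=\sum_jb_jv_j$ in \eqref{eq:lowrank}. The left side becomes
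\[
\Phi(y_0)\,(a_1b_1+\dots+a_\kappa b_\kappa)^\mu .
\]
Consider its matrix of coefficients, with rows and columns indexed by the monomials of degree $\mu$ in $a$ and in $b$. The matrix is diagonal, and its diagonal entries are $\Phi(y_0)$ times multinomial coefficients. Its rank is thus $\binom{\kappa+\mu-1}{\mu}$. By \eqref{eq:lowrank}, the rank is at most $\|f\|$.
\end{proof}

\paragraph{The flat case.}

\begin{lemma}\label{lem:flat}
Let $W^\circ$ be a dense Zariski open subset of the smooth locus of $W$. Suppose that $W$ is not $\kappa$-curved at any point of $W^\circ$. Then there is a coset $K$ of codimension less than $c(\kappa+2)$ such that $W\cap K$ has a component of codimension at most $c-1$ in $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:gauss}, the locally closed set
\[
\{(z,\gamma)\in N:\ z\in W^\circ,\ \gamma\ne0,\ \rank d\Gamma_{(z,\gamma)}<c(\kappa+1)\}
\]
projects onto $W^\circ$. Inside it, choose a smooth irreducible locally closed subvariety $S$ whose projection to $W$ is dominant and has finite fibres. Then $\dim S=\dim W$.

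The differential of $\Gamma|_S$ has rank less than $c(\kappa+1)$ everywhere. Since the characteristic is zero, $\Gamma(S)$ has dimension less than $c(\kappa+1)$. Hence every component of a nonempty fibre of $\Gamma|_S$ has codimension less than $c(\kappa+1)$ in $S$.

Fix $\gamma\in\Gamma(S)$. Let $V\subseteq W$ be the closure of the projection of a component of the fibre over $\gamma$. It has codimension less than $c(\kappa+2)$ in $\T$. The vector $\gamma$ is conormal to $W$ at the general point of $V$, so $\sum_i\gamma_i\,dX_i/X_i$ vanishes on a dense open subset of $V$. By Lemma~\ref{lem:ax}, $\gamma$ lies in the complex span of a lattice $\Lambda$ of rank less than $c(\kappa+2)$, with $\Z^n/\Lambda$ torsion-free.

There are only countably many lattices, and an irreducible complex variety is not a countable union of proper closed subsets. So a single $\Lambda$ works for all of $S$. Change variables so that $\Lambda=\Z^r\times\{0\}$, where $r<c(\kappa+2)$, and let $\pi$ be the projection to the first $r$ coordinates.

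At a general point of $W$, some nonzero combination of $dX_1/X_1,\dots,dX_r/X_r$ now vanishes on the tangent space. Thus the differential of $\pi|_W$ is not surjective there, and $\pi(W)$ has dimension at most $r-1$. Take $a\in\pi(W)$ and put $K=\pi^{-1}(a)$. Every component of $W\cap K$ has dimension at least $(n-c)-(r-1)$, whereas $\dim K=n-r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We use induction on $c$, for all $n$ at once. If $f=0$, the coset $\T$ works. This covers the case $c=0$.

Otherwise, let $W^\circ$ be a dense open set of smooth points of $W$ on which the multiplicity of $f$ is constant, say equal to $\mu'\ge\mu$. We have
\[
\binom{\kappa+\mu'-1}{\mu'}\ge\binom{\kappa+\mu-1}{\mu}>\|f\| .
\]
By Lemma~\ref{lem:curved}, $W$ is not $\kappa$-curved at any point of $W^\circ$. Lemma~\ref{lem:flat} then gives a coset $K$ of codimension at most $c(\kappa+2)-1$, and a component $W'$ of $W\cap K$ of codimension at most $c-1$ in $K$.

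The restriction $f|_K$ has at most $\|f\|$ terms and multiplicity at least $\mu$ along $W'$. By induction it vanishes on a coset of codimension at most $\lambda(c-1)$ in $K$. That coset has codimension at most $\lambda(c)$ in $\T$.
\end{proof}

\section{Counting High-Dimensional Factors}\label{sec:products}

We now prove Theorem~\ref{thm:main1}. The induction keeps track of the following joint notion of dimension.

\begin{definition}
Nonzero Laurent polynomials $g_1,\dots,g_m$ are \emph{$k$-independent} if $\dim\prod_{i\in I}g_i\ge k|I|$ for every $I\subseteq\{1,\dots,m\}$.
\end{definition}

Any $m$ polynomials of dimension at least $km$ are $k$-independent, even if they are all equal.

\begin{lemma}\label{lem:meet}
Let $g_1,\dots,g_m$ be $k$-independent for an integer $k\ge1$. Then there is $w\in\R^n$ such that $\init_w g_1,\dots,\init_w g_m$ are $(k-1)$-independent and all vanish on one irreducible subvariety of $\T$ of codimension at most $m$.
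\end{lemma}

\begin{proof}
Take $Y$, $A_i$ and $\phi_i$ as in Section~\ref{sec:toric}, and let $H$ be an ample line bundle on $Y$. Independence implies $km\le n$. For $0\le j\le m$, define the class
\[
\beta_j=A_1^{k-1}\cdots A_j^{k-1}\cdot A_{j+1}^{k}\cdots A_m^{k}\cdot H^{n-km},
\]
which has codimension $n-j$. We construct irreducible subvarieties $Y=V_0\supset V_1\supset\dots\supset V_m$ such that $V_j$ has codimension $j$, the sections $g_1,\dots,g_j$ vanish on $V_j$, and $V_j\cdot\beta_j>0$.

For $j=0$, positivity follows from (T1) and $k$-independence. Given $V_{j-1}$, choose a section of $A_j$ that does not vanish identically on $V_{j-1}$. Take $g_j$ if it qualifies. Otherwise take any such section, which exists by global generation. The zeros of the section on $V_{j-1}$ form an effective cycle, whose product with $\beta_j$ is
\[
V_{j-1}\cdot A_j\cdot\beta_j=V_{j-1}\cdot\beta_{j-1}>0 .
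\]
Some component $V_j$ of this cycle has $V_j\cdot\beta_j>0$. In both cases $g_j$ vanishes on $V_j$.

Let $O$ be the orbit containing the generic point of $V_m$, and let $w$ be given by (T2). The set $V_m\cap O$ has codimension at most $m$ in $O$. Its preimage in $\T$ has the same codimension, and every $\init_w g_i$ vanishes on it. Any component of this preimage is the required subvariety.

Finally, suppose that $\dim\prod_{i\in I}\init_w g_i<(k-1)|I|$ for some $I$. By (T2), the image of $V_m$ under $(\phi_i)_{i\in I}$ has dimension less than $(k-1)|I|$. Choose $k-1$ general sections of $A_i$ for each $i\in I$. Together they have no common zero on $V_m$. This gives $V_m\cdot\beta_m=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:product}
Let $m,\kappa\ge1$ and $j\ge0$ be integers. Let $g_1,\dots,g_m$ be $(3m^2\kappa j)$-independent, and let $f$ be a nonzero multiple of $g_1\cdots g_m$. Then
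\[
\|f\|\ge\min\left\{\binom{\kappa+m-1}{m},\ 2^j\right\}.
\]
\end{theorem}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $j\ge1$, put $k=3m^2\kappa j$, and assume that $\|f\|<\binom{\kappa+m-1}{m}$.

Apply Lemma~\ref{lem:meet}. The polynomial $\init_w f$ is nonzero, has at most $\|f\|$ terms, and is divisible by $\prod_i\init_w g_i$. So it has multiplicity at least $m$ along a subvariety of codimension at most $m$. By Theorem~\ref{thm:mult}, it vanishes on a coset of codimension
\[
r\le\lambda(m)\le m^2(\kappa+2)-1\le3m^2\kappa-1 .
\]

Lemma~\ref{lem:halve} gives a coset $K$ such that $f'=(\init_w f)|_K$ is nonzero and $\|f'\|\le\|f\|/2$. Put $g_i'=(\init_w g_i)|_K$. Their product divides $f'$, and for nonempty $I$,
\[
\dim\prod_{i\in I}g_i'\ \ge\ (k-1)|I|-r\ \ge\ (k-1-r)|I|\ \ge\ 3m^2\kappa(j-1)\,|I| .
\]
Since $\|f'\|<\binom{\kappa+m-1}{m}$, the induction hypothesis gives $\|f'\|\ge2^{j-1}$. Hence $\|f\|\ge2^j$.
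\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Suppose that $b^m>s$. After discarding some of the $g_i$, we may assume that $m$ is the least integer with this property. Then $1\le m\le\ell$.

Put $\kappa=bm$. Each $g_i$ has dimension at least $3b\ell^5\ge m\cdot3m^2\kappa\ell$, so the $g_i$ are $(3m^2\kappa\ell)$-independent. Also $\binom{\kappa+m-1}{m}\ge(\kappa/m)^m=b^m$. Theorem~\ref{thm:product} gives $\|f\|\ge\min\{b^m,2^\ell\}>s$, a contradiction.
\end{proof}

\section{Sparsity of Divisors of General Sparse Polynomials}\label{sec:divisors}

It remains to control the factors of low dimension. There may be very many of them, but together they span few dimensions. The argument is the comparison of leading and trailing coefficients from~\cite{BKRS26}, applied in an arbitrary direction.

\begin{lemma}\label{lem:low}
Let $f$ be nonzero and $s$-sparse with individual degree at most $D$. Let $h$ be a divisor of $f$ that is a product of polynomials of dimension at most $k$. Then $\dim h\le k\log s$, and every divisor of $h$ has at most $(D+1)^{k\log s}$ terms.
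\end{lemma}

\begin{proof}
Among the given factors of $h$, greedily choose $h_1,\dots,h_p$ with
\[
L(h_i)\not\subseteq L(h_1)+\dots+L(h_{i-1}),
\]
until their spaces sum to $L(h)$. Then $\dim h\le kp$.

We claim that every nonzero multiple $F$ of $h_1\cdots h_p$ has at least $2^p$ terms. This is trivial for $p=0$. For $p\ge1$, choose $w$ orthogonal to $L(h_1),\dots,L(h_{p-1})$ but not to $L(h_p)$. Then $\langle w,\cdot\rangle$ is not constant on the support of $F$, so $\init_wF$ and $\init_{-w}F$ have disjoint supports. Both are nonzero multiples of $h_1\cdots h_{p-1}$, and the claim follows by induction. Taking $F=f$ gives $p\le\log s$.

The exponents of a divisor of $h$ lie in an affine space of dimension at most $\dim h$. A point of that space is determined by a fixed set of at most $\dim h$ coordinates, and each coordinate lies in $\{0,\dots,D\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
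Consider any factorization of any divisor of $f$. By Theorem~\ref{thm:main1} with $b=2$, at most $\log s$ of the factors have dimension at least $6\ell^5$. By Lemma~\ref{lem:low}, the product of the others has dimension at most $6\ell^6$, and each of its divisors has at most $(D+1)^{6\ell^6}$ terms.

For the first part, apply this to the irreducible factorization of $f$ over $\F$. For the second, apply it to the given product of $t$-sparse polynomials, and use $\|gh\|\le\|g\|\,\|h\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
For the first part, expand $g_1,\ g_1g_2,\ \dots$ in turn, and reject if a partial product has more than $Q$ terms. Otherwise compare the final product with $f$. By Theorem~\ref{thm:main2}, a correct factorization is never rejected.

For the second part, divide $f$ by $g$ using a lexicographic monomial order. Accept when the remainder becomes zero. Reject if its leading monomial is not divisible by that of $g$, or if more than $Q$ steps are needed. If $g$ divides $f$, then each step produces one term of $f/g$. This quotient is a product of $t$-sparse polynomials, so it has at most $Q$ terms.

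In both procedures, bit lengths are polynomial in the number of steps and the input size.
\end{proof}

\section{Bounded Individual Degree Divisors over the Rationals}\label{sec:rational}

We now prove Theorem~\ref{thm:main3}. Call a polynomial \emph{admissible} if it is nonzero, monomial-free and $t$-sparse, and has individual degree at most $d$. Let $C$ be the constant from Corollary~\ref{cor:lenstra}.

We first record a version of the Sylvester rank formula for several polynomials. Preserving such ranks with a hitting set is a technique from~\cite{BV25,CS26}.

\begin{lemma}\label{lem:sylvester}
Let $\cF$ be a finite nonempty set of nonzero polynomials in one variable $X$ over an infinite field, with largest degree $e\le d$. The span of $\{X^ia:a\in\cF,\ 0\le i\le d\}$ has dimension $d+1+e-\deg\gcd\cF$.
\end{lemma}

\begin{proof}
After dividing by the gcd, we may assume that it is $1$. Take $a\in\cF$ of degree $e$, and a linear combination $a'$ of $\cF$ that is prime to $a$. Every polynomial of degree at most $d+e$ can be written as $ua+va'$ with $\deg v<e$. This forces $\deg u\le d$. So the span consists of all polynomials of degree at most $d+e$.
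\end{proof}

\begin{lemma}[Shortening a list]\label{lem:shorten}
Let $f\in\Q[X_1,\dots,X_n]$ be nonzero and $s$-sparse with individual degree at most $D$. Let $\cC$ be a list of pairwise non-proportional admissible polynomials. In deterministic time $\poly(|\cC|,n,s,D,d!,t^d)$, one can find a sublist of size at most $s^{Cd}$ that contains every member of $\cC$ dividing $f$.
\end{lemma}

\begin{proof}
Put $f^{(1)}=f$. Given $f^{(j)}\in\Q[X_j,\dots,X_n]$, view it as a polynomial in $X_j$. Let $\kappa_j$ be its number of nonzero coefficients, and let $f^{(j+1)}$ be a sparsest one. Then $\|f^{(j+1)}\|\le\|f^{(j)}\|/\kappa_j$, so
\begin{equation}\label{eq:kappa}
\kappa_1\kappa_2\cdots\kappa_n\le s .
\end{equation}

\emph{The test.}
For $g\in\cC$, let $\cF_j(g)\subseteq\Q[X_j,\dots,X_n]$ be the set of nonzero coefficients of $g$ as a polynomial in $X_1,\dots,X_{j-1}$. For $p\in\Q^n$, substitute $X_i=p_i$ for all $i>j$ in these coefficients. Let $\sigma_j(g,p)\in\Q[X_j]$ be the monic gcd of the results, or $0$ if they all vanish. Say that $g$ \emph{passes at $p$} if
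\[
\sigma_j(g,p)\ \text{ divides }\ f^{(j)}(X_j,p_{j+1},\dots,p_n)\qquad\text{for all }j .
\]
A divisor $g$ of $f$ passes at every $p$. Indeed, $f^{(j)}$ is a coefficient of $f$ with respect to $X_1,\dots,X_{j-1}$, so it lies in the ideal generated by $\cF_j(g)$.

\emph{A point that separates the candidates.}
Let $\sigma_j(g)$ be the monic gcd of $\cF_j(g)$ in the ring $\Q(X_{j+1},\dots,X_n)[X_j]$. By Gauss's lemma it is, up to a unit, the product with multiplicities of the irreducible factors of $g$ that involve $X_j$ and no earlier variable. So for distinct $g,g'\in\cC$ there is a $j$ with $\sigma_j(g)\ne\sigma_j(g')$. Equivalently, the gcds of the three sets
\[
\cF_j(g),\qquad\cF_j(g'),\qquad\cF_j(g)\cup\cF_j(g')
\]
do not all have the same degree.

For each of these sets, form the coefficient matrix of the polynomials in Lemma~\ref{lem:sylvester}, with $X=X_j$. It has $2d+1$ columns, and its entries are $t$-sparse polynomials in $X_{j+1},\dots,X_n$. Fix a nonzero minor of the largest possible size. It has at most $(2d+1)!\,t^{2d+1}$ terms and individual degree at most $d(2d+1)$.

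Call $p$ \emph{good} if, for all $j$ and all $g,g'\in\cC$, the following are nonzero at $p$: the nonzero entries of these matrices, the chosen minors, and $f^{(j+1)}$. Substituting a good point preserves the ranks and the degrees in $X_j$. By Lemma~\ref{lem:sylvester}, it preserves the degrees of all the gcds. Hence the tuples $(\sigma_j(g,p))_{j\le n}$, for $g\in\cC$, are pairwise distinct.

\emph{Counting the survivors.}
Use Theorem~\ref{thm:ks} to construct, in the stated time, a set that contains a good point $p$. Keep the members of $\cC$ that pass at all points of this set.

At $p$, the polynomial $f^{(j)}(X_j,p_{j+1},\dots,p_n)$ is nonzero and has at most $\kappa_j$ terms. For a survivor $g$, the polynomial $\sigma_j(g,p)$ is a monic divisor of it of degree at most $d$. It is prime to $X_j$, since $g$ is monomial-free and $p$ keeps all nonzero entries nonzero. By Corollary~\ref{cor:lenstra} and \eqref{eq:kappa}, there are at most $\prod_j\kappa_j^{Cd}\le s^{Cd}$ survivors.
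\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
For the divisor bound, take $t=(d+1)^n$ and apply Lemma~\ref{lem:shorten} to the list of all admissible divisors of $f$, up to scalars.

For the algorithm, scale $f$ to have integer coefficients, and let $R$ be the sum of their absolute values. Put $F_n=f$, and let $F_{i-1}$ be the leading coefficient of $F_i$ in $X_i$. Each $F_i$ is nonzero and $s$-sparse. By Mahler's inequality~\cite{Mah62}, a primitive integer divisor of $F_i$ of individual degree at most $d$ has coefficients of absolute value at most $2^{nd}R$.

Start with $\cL_0=\{1\}$. For $i=1,\dots,n$, do the following.
\begin{enumerate}
\item Construct the generator $\cG$ of Theorem~\ref{thm:ks} for $X_1,\dots,X_{i-1}$, with sparsity $\max\{s,t\}$ and individual degree $2D$. Put $M_0=(X_1\cdots X_{i-1})^d$.
\item Factor the five-variate polynomial $F_i(\cG,X_i)$, which takes deterministic polynomial time~\cite{Kal85}. List its monic divisors $\rho$ of degree at most $d$ in $\Q(Z_1,\dots,Z_4)[X_i]$. There are at most $(D+1)^d$ of them.
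\item For each $\rho$ and each $h\in\cL_{i-1}$, run the recovery procedure of Theorem~\ref{thm:ks} on every $X_i$-coefficient of $(M_0h)(\cG)\cdot\rho$. Skip the pair if a coefficient is not a polynomial, or if the procedure fails within its time bound. Otherwise assemble the outputs into a polynomial in $X_1,\dots,X_i$.
\item Divide each nonzero result by its largest monomial divisor, and scale it to a primitive integer polynomial. Keep it if it is admissible and its coefficients are at most $2^{nd}R$ in absolute value. Remove proportional duplicates.
\item Apply Lemma~\ref{lem:shorten} to this list and to $F_i$. Call the result $\cL_i$.
\end{enumerate}
The output is $\cL_n$.

We show by induction that $\cL_i$ contains a scalar multiple of every admissible divisor $g$ of $F_i$. This is clear for $i=0$. For $i\ge1$, the leading coefficient $g_*$ of $g$ in $X_i$ divides $F_{i-1}$. After scaling $g$, the induction hypothesis gives $g_*=Mh$, where $h\in\cL_{i-1}$ and $M$ is a monomial dividing $M_0$.

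Both $g_*(\cG)$ and $F_i(\cG,X_i)$ are nonzero. Hence $\rho=g(\cG,X_i)/g_*(\cG)$ occurs in Step~2, and
\[
(M_0h)(\cG)\cdot\rho=\Bigl(\frac{M_0}{M}\,g\Bigr)(\cG,X_i).
\]
The polynomial $(M_0/M)g$ is $t$-sparse and has individual degree at most $2d$, so Step~3 recovers it. Step~4 turns it into a scalar multiple of $g$, which Step~5 keeps.

Every $\cL_i$ has at most $s^{Cd}$ members, and Step~4 bounds their bit lengths. Since $d!\le D^d$, each round takes time $\poly(n,(stD)^d)$.
\end{proof}

\section{Future Directions and Open Questions}

\begin{enumerate}
\item Do the exceptional irreducible factors in Theorem~\ref{thm:main2} have quasipolynomially many terms? A positive answer would give a quasipolynomial bound for every divisor. Long division would then be an unconditional quasipolynomial-time divisibility test.

\item We have not optimized the exponents $5$ and $6$. Can one always remove $O(\log s)$ factors so that the rest has dimension $O(\log s)$? This would improve the bound in Theorem~\ref{thm:main2} to $(t(D+1))^{O(\log s)}$, matching \eqref{eq:cyclo}.

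\item Can the list in Theorem~\ref{thm:main3} be reduced to the true divisors in polynomial time, even for $d=1$?
\end{enumerate}

\end{document}
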